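\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
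\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\rH}{\mathrm H}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IO}{I\Omega}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Nor}{\mathrm{Nor}}
\newcommand{\Hor}{\mathrm{Hor}}
\newcommand{\Null}{\mathrm{Null}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Inertia groupoids and Hodge modules]{Inertia Groupoids, Hodge Modules and the Hochschild--Kostant--Rosenberg Theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hochschild homology of an orbifold is the space of differential forms on its twisted sectors. We find what replaces these forms when the stabilizers have positive dimension. For a reductive group acting on a smooth complex variety with good quotient $X$, we prove that the complex of $p$-forms of the quotient stack splits over $X$ into intersection Du Bois complexes of the Luna strata, with explicit coefficients. This gives a closed formula for the Hochschild homology of any compact Lie group action near each point of its inertia space, and so for the local models of all proper Lie groupoids. As an application we prove Brylinski's conjecture for every action whose orbit space is a Riemannian orbifold.
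\end{abstract}

\maketitle

\section{Introduction}

When a finite group $K$ acts on a manifold $M$, the Hochschild homology of the convolution algebra is the space of differential forms on the \emph{inertia orbifold},
\begin{equation}\label{finite}
HH_k(C^\infty(K\ltimes M))\cong\bigoplus_{(s)}\Omega^k(M^s)^{C(s)} .
\end{equation}
Here $(s)$ runs over the conjugacy classes and $C(s)$ is the centralizer. This form of the Hochschild--Kostant--Rosenberg theorem holds for all orbifolds \cite{BN,Cr} and has an algebraic version \cite{Ba}. On the topological side, Lupercio and Uribe \cite{LU} identified the homology of the inertia groupoid of an orbifold with that of its ghost loop space, and compared it with Chen--Ruan cohomology and $K$-theory. All these results use that the stabilizers are finite. Our aim is to find what takes the place of (\ref{finite}) when they are not.

Let us explain where the difficulty lies. Let $K$ be a compact Lie group, and give $M$ an invariant metric. The objects of the inertia groupoid form the singular space $\Lambda=\{(s,x)\in K\times M \mid sx=x\}$. The \emph{local model} at $(s,x)\in\Lambda$ is the representation of $H=K_x\cap C(s)$ on the space $W$ of $s$-invariant vectors normal to the orbit of $x$. Brylinski \cite{Br} and Block--Getzler \cite{BG} showed that Hochschild homology is governed by a Koszul complex. For the local model its homology is
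\begin{equation}\label{koszul}
\cK_k(H,W):=\rH_k\big((\C[\fh\times W]\otimes\wedge^\bullet W^*)^H,\ \iota_{\xi w}\big),
\end{equation}
where the differential at $(\xi,w)\in\fh\times W$ is contraction with $\xi w$. The problem is to compute it. Already for $W=\fh$ and $k=0$ it is the ring of invariant functions on the commuting scheme, which Li, Nadler and Yun \cite{LNY} determined through Langlands duality. Brylinski proposed an answer in terms of \emph{basic relative forms} on $\Lambda$. Pflaum, Posthuma and Tang \cite{PPT} stated this as a conjecture and proved it for the circle. They also reduced the case of a proper Lie groupoid, stalk by stalk, to that of a linear action.

The general answer involves the \emph{intersection Du Bois complexes} $\IO^p_Z(\cE)$ of a variety $Z$ with coefficients in a local system $\cE$ (see the Appendix). They are related to intersection cohomology as the sheaves $\Omega^p$ are related to the cohomology of a smooth variety. Our main theorem is algebraic. Write $\Omega^p_{[Y/G]}$ for the direct image on $X$ of the $p$-th exterior power of the cotangent complex of the stack $[Y/G]$.

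\begin{theorem}\label{main}
Let a complex reductive group $G$ act on a smooth variety $Y$ with a quasi-projective good quotient $X$. For every $p$ there is an isomorphism in $D^b_{\rm coh}(X)$
$$\Omega^p_{[Y/G]}\ \cong\ \bigoplus_{S}\ \bigoplus_{j=0}^p\ \IO^{p-j}_{\bar S}(\cE^j_S)[-j].$$
Here $S$ runs over the Luna strata of $X$. If $S$ has stabilizer $L$ and normal representation $N$, with null cone $N^{\nil}$, then $\cE_S^j$ is the local system with fiber
$$\ker\big(\rH^{2j}(BL;\Q)\to \rH^{2j}_L(N\smallsetminus N^{\nil};\Q)\big).$$
\end{theorem}

For a real representation $W$ of a compact group $H$ all the terms are explicit. Let $L=H_w$ be an isotropy group, with normalizer $\Nor(L)$, and let $N_L$ be the orthogonal complement of $\fh w+W^L$ in $W$. Put
$$X_L:=\operatorname{Spec}\C[W^L]^{\Nor(L)^0},\qquad
E_L:=\{\varphi\in\C[\fl]^L \mid \operatorname{Pf}(\xi|_{N_L}) \text{ divides }\varphi\}.$$
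The Pfaffian is $1$ if $N_L=0$, and it is $0$ if $\dim N_L$ is odd. Let $\cR=\C[\fh\times W]^H$, and let $\cR^\infty$ be the ring of germs at the origin of smooth invariant functions on $\fh\times W$.

\begin{theorem}\label{hkr}
Let a compact Lie group $K$ act on a manifold $M$. Then $HH_k(C^\infty(K\ltimes M))$ is the space of sections of a fine sheaf on $\Lambda/K$. Its stalk at a point with local model $(H,W)$ is $\cK_k(H,W)\otimes_{\cR}\cR^\infty$, and
\begin{equation}\label{formula}
\cK_k(H,W)\ \cong\ \bigoplus_{(L)}\ \bigoplus_{q\geq0}\ \Big(\rH^q(X_L,\IO^{k+q}_{X_L})\otimes E_L\Big)^{\Nor(L)},
\end{equation}
where $(L)$ runs over the conjugacy classes of isotropy groups of $W$. Taylor expansion maps $HH_k$ onto the completion of (\ref{formula}) by degree, and a class is zero if all its Taylor expansions are zero.
\end{theorem}

For finite $K$ only the principal isotropy group and $q=0$ contribute, and we recover (\ref{finite}). In general the terms with $q>0$ do occur (Example \ref{klein}). They disappear when all the slice representations are \emph{polar}, which by \cite{LT} means exactly that $M/K$ is a Riemannian orbifold. In this case the local formulas assemble into a global one.

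\begin{theorem}\label{polar}
If all the slice representations of $M$ are polar, then Brylinski's map
$$\Phi\colon HH_k(C^\infty(K\ltimes M))\longrightarrow\Omega^k_{\rm bas}(\Lambda)$$
to the space of basic relative forms is an isomorphism.
\end{theorem}

This covers the conjugation action of $K$ on itself, the isotropy actions on symmetric spaces, and all actions of cohomogeneity at most two. The proof also yields the derived Chevalley restriction theorem for the commuting scheme of a reductive Lie algebra, with no use of Langlands duality (Corollary \ref{chevalley}).

The closest earlier results concern constructible sheaves. Kinjo \cite{Ki} proved the decomposition theorem for the map $[Y/G]\to X$; see also Hennecart \cite{He}. Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP} determined the summands for orthogonal stacks, indexed in a different way. Theorem \ref{main} is the counterpart of these results for coherent sheaves. It is not a formal consequence of them, since Saito's passage from Hodge modules to differential forms commutes with proper maps and $[Y/G]\to X$ is not proper. We approximate this map by projective ones, an idea taken from \cite{MR,Ki}. The approximations are singular, and the main point is that their singularities do not affect $p$-forms in low degrees. We prove this with a duality argument in the spirit of Kebekus and Schnell \cite{KS}. For earlier work on the Hodge cohomology of quotient stacks we refer to \cite{Te,HLP,KP,To}.

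\section{Quotient groupoids}

Varieties are defined over $\C$, and singular cohomology has rational coefficients. In this section and the next two, $G$ is a reductive group, not necessarily connected, and $Y$ is a smooth $G$-variety. We fix a good quotient $\pi\colon Y\to X$, that is, an invariant affine morphism with $\cO_X=(\pi_*\cO_Y)^G$. We assume that $X$ is quasi-projective, and we may assume that it is irreducible.

\subsection{Differential forms}\label{forms}

For a smooth $G$-variety $Y'$ with an invariant morphism $\pi'\colon Y'\to X$ we put
$$\Omega^p_{[Y'/G]}:=\Big(R\pi'_*\big(\Omega^p_{Y'}\to\fg^*\otimes\Omega^{p-1}_{Y'}\to\cdots\to S^p\fg^*\otimes\cO_{Y'}\big)\Big)^G .$$
The inner complex lies in degrees $0,\dots,p$, and its differential is contraction with the vector fields of the action. It is the $p$-th exterior power of the cotangent complex of $[Y'/G]$. The following properties are standard (see \cite{Te,To}).

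\begin{itemize}
\item[(a)] $\Omega^p_{[Y'/G]}$ depends only on the stack $[Y'/G]$ over $X$, and it commutes with \'etale base change on $X$. If $Y'\to Y'/G$ is a principal bundle, it is the derived direct image of $\Omega^p_{Y'/G}$.
\item[(b)] Removing from $Y'$ a closed invariant subset of codimension $c$ does not change the cohomology sheaves in degrees $<c-1$.
\item[(c)] Let $U$ be a representation of $G$, and let $h$ be the equivariant first Chern class of $\cO(1)$ on $\PP(U)$. Then
$$\Omega^p_{[Y\times\PP(U)/G]}\cong\bigoplus_{0\le k<\dim U}h^k\,\Omega^{p-k}_{[Y/G]}[-k].$$
\end{itemize}

The classifying space of the action groupoid is $EG\times_GY'$. We write $\cA_{Y'}$ for the derived direct image of its constant sheaf on $X$, in the analytic topology. The analogues of (a), (b) and (c) hold for $\cA_{Y'}$, with $h$ of degree $2$.

\subsection{Strata}

Let $x\in X$, let $Gy$ be the closed orbit over $x$, and put $L=G_y$. Write the normal space to the orbit as $F\oplus N$, where $L$ acts trivially on $F$ and $N^L=0$. By Luna's slice theorem \cite{Lu1}, \'etale locally near $x$ the map $\pi$ is
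$$G\times_L(F\times N)\longrightarrow F\times N\git L.$$
The points with stabilizer conjugate to $L$ correspond to $F\times\{0\}$. The connected components of the sets of such points are the \emph{Luna strata}, and $N$ is the \emph{normal representation} of the stratum $S$ through $x$. The null cone $N^\nil$ is the fiber of $N\to N\git L$ over the origin.

Contracting $N$ we see that $\cH^m(\cA_Y)|_S$ is a local system with fiber $\rH^m(BL)$. Its monodromy comes from the group of components of the normalizer of $L$, so it is finite. The local system $\cE^j_S$ of Theorem \ref{main} is a subsystem of $\cH^{2j}(\cA_Y)|_S$.

The next definition is the usual device for reading off the multiplicities in the decomposition theorem; compare \cite{dCM}.

\begin{definition}
Let $Z\subset X$ be an irreducible closed subvariety, and let $u$ be the inclusion of its complement. For a constructible complex $\cC$ bounded below, $\cM_Z^m(\cC)$ is the restriction of
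$$\ker\big(\cH^m(\cC)\to\cH^m(Ru_*u^*\cC)\big)$$
to a sufficiently small dense open subset of $Z$.
\end{definition}

This is an additive functor of $\cC$, and it depends only on $\tau_{\le m}\cC$.

\begin{lemma}\label{mult}
\begin{itemize}
\item[(i)] $\cM^m_Z(\IC_{Z'}(\cL)[-m'])$ is $\cL$ if $(Z,m)=(Z',m')$, and it is zero otherwise.
\item[(ii)] $\cM_Z^m(\cA_Y)$ is $\cE^j_S$ if $Z$ is the closure of a Luna stratum $S$ and $m=2j$, and it is zero otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) only the case $Z\subsetneq Z'$ needs an argument. Near a general point of $Z$, Deligne's construction presents the intersection complex as a truncation $\tau_{\le a}$ of $Ru_*u^*\IC_{Z'}(\cL)$. So the kernel is zero.

For (ii), let $x$ be a general point of $Z$ and let $S$ be its stratum. If $Z\ne\bar S$, a nonzero germ of $\cH^m(\cA_Y)$ at $x$ remains nonzero at the nearby points of $S\smallsetminus Z$, so the kernel is zero. If $Z=\bar S$, the slice theorem and the dilations of $N$ identify the map on stalks with $\rH^m(BL)\to\rH^m_L(N\smallsetminus N^\nil)$. Finally $\rH^m(BL)=0$ for odd $m$.
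\end{proof}

We call $N$ \emph{orthogonal} if $L^0$ preserves a nondegenerate quadratic form on it. Then $N$ is the complexification of a real representation $N_\R$ of a maximal compact subgroup of $L^0$. Its Euler class $e\in\rH^*(BL^0)$ is the Pfaffian, up to a nonzero constant.

\begin{lemma}\label{pfaffian}
If $N$ is orthogonal, a class in $\rH^*(BL)$ vanishes on $N\smallsetminus N^\nil$ if and only if its image in $\rH^*(BL^0)$ is divisible by $e$.
\end{lemma}

\begin{proof}
Restriction from $L$ to $L^0$, and from $L^0$ to a maximal torus $T$, is injective in rational equivariant cohomology. The groups $L$ and $L^0$ have the same null cone, so we may assume $L=L^0$.

An invariant Euclidean form on $N_\R$ is an invariant polynomial. Hence the unit sphere of $N_\R$ does not meet $N^\nil$. By the Gysin sequence, a class vanishing on this sphere is divisible by $e$.

Conversely we must show that $e$ vanishes in $\rH^*_T(N\smallsetminus N^\nil)$. If $N^T\neq0$ then $e=0$. Otherwise a generic one-parameter subgroup of $T$ splits $N$ into positive and negative parts $N^+\oplus N^-$, and $e=\pm e(N^-)$. Since $N^+\subset N^\nil$, the projection to $N^-$ is a nowhere vanishing equivariant section over $N\smallsetminus N^\nil$. So $e(N^-)$ vanishes there.
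\end{proof}

\section{Projective models for quotients}

Choose an embedding $G\subset SL_n$ and an integer $r\ge n$. Let
$$U=\operatorname{Hom}(\C^r,\C^n)\oplus\C^r,$$
where $G$ acts trivially on both copies of $\C^r$. Let $\PP=\PP(U)$, and let $\PP^\circ$ be the set of points $[a:t]$ with $a$ surjective and $t\ne0$. Its complement has codimension at least $r-n+1$. Put
$$Q:=\operatorname{Proj}_X\,(\pi_*\cO_Y\otimes S^\bullet U^*)^G .$$
This is the good quotient of the semistable part of $Y\times\PP$. It is irreducible, and the map $f\colon Q\to X$ is projective. A power of $\cO(1)$ descends to an $f$-ample line bundle, so $h$ defines an $f$-ample rational class on $Q$.

\begin{lemma}\label{codim}
$Y\times\PP^\circ$ is a principal $G$-bundle over a smooth open subset $Q^\circ$ of $Q$. The complement of $Q^\circ$ has codimension at least $c:=r-n+1-\dim G$.
\end{lemma}

\begin{proof}
The coordinates of $t$ are invariant, so the points with $t\ne0$ are semistable. If $a$ is surjective, then $g\mapsto ga$ is a closed embedding of $SL_n$. Hence in each chart $t_i\neq0$ the points of $Y\times\PP^\circ$ have closed orbits and trivial stabilizers. The first claim now follows from the slice theorem. It gives $d:=\dim Q=\dim(Y\times\PP)-\dim G$. The set $Q\smallsetminus Q^\circ$ is the image of a subset of $Y\times(\PP\smallsetminus\PP^\circ)$, which gives the second claim.
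\end{proof}

We say that a statement holds \emph{in low degrees} if it holds in all degrees below a bound that, for fixed $p$, tends to infinity with $r$. Let $f^\circ=f|_{Q^\circ}$, and consider the complex of Hodge modules
$$\cB:=f_*\IC_Q .$$
The functors $\Gr^p$ and the properties (H1)--(H5) are recalled in the Appendix.

\begin{proposition}\label{approx}
There are natural maps, compatible with multiplication by $h$,
\begin{gather}
\cB\longrightarrow Rf^\circ_*\Q\longleftarrow\bigoplus_k h^k\cA_Y[-2k],\label{top}\\
\Gr^p\cB\longrightarrow Rf^\circ_*\Omega^p_{Q^\circ}\longleftarrow\bigoplus_kh^k\,\Omega^{p-k}_{[Y/G]}[-k].\label{coh}
\end{gather}
They induce isomorphisms on cohomology sheaves in low degrees. Moreover, in low degrees the stalks of $\cH^{2j}(\cB)$ are Hodge structures of type $(j,j)$.
\end{proposition}

\begin{proof}
The maps on the right are the restrictions from $Y\times\PP$ to $Y\times\PP^\circ$. They are isomorphisms in low degrees by (a), (b) and (c) of \S\ref{forms}.

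The maps on the left are the restrictions from $Q$ to $Q^\circ$. In (\ref{coh}) we use that $\Gr^p\cB=Rf_*\IO^p_Q$ by (H1), and the compatibility with $h$ is (H4) on $Q^\circ$. Let $i\colon D\to Q$ be the inclusion of the complement of $Q^\circ$. The cosupport condition puts $i^!\IC_Q$ in degrees $>c$, and this settles (\ref{top}).

For (\ref{coh}) we use the duality (H2), which gives
$$R\underline\Gamma_D\,\IO^p_Q\cong R\mathcal{H}om\big(\IO_Q^{d-p},\,R\underline\Gamma_D\,\omega_Q^\bullet\big)[-d].$$
By (H3) the complex $\IO_Q^{d-p}$ lies in degrees $\le p$. The dualizing complex $\omega_Q^\bullet$ is represented by a complex whose term of degree $-a$ is a sum of injective hulls at the generic points of the $a$-dimensional subvarieties. So $R\underline\Gamma_D\,\omega_Q^\bullet$ lies in degrees $\geq-\dim D$. Therefore $R\underline\Gamma_D\,\IO^p_Q$ lies in degrees
$$\geq d-\dim D-p\geq c-p .$$
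The same bound holds after applying $Rf_*$, and it tends to infinity with $r$.

Finally let $Gy$ be the closed orbit over $x$, and put $L=G_y$. The variety $\PP^\circ/L$ lies in $f^{-1}(x)\cap Q^\circ$. Restriction to it is a morphism of mixed Hodge structures $\cH^m(\cB)_x\to\rH^m(\PP^\circ/L)$. It is bijective in low degrees, since by (\ref{top}) both sides are $\rH^m_L(\PP)$. For a maximal torus $T\subset L$ the target injects into $\rH^m(\PP^\circ/T)$. In low degrees this group is spanned by products of Chern classes of algebraic line bundles, which proves the last claim.
\end{proof}

\section{The decomposition}

\subsection{Reductive groups}

We now divide both sides of (\ref{top}) and (\ref{coh}) by $h$.

\begin{proof}[Proof of Theorem \ref{main}]
For $i\le d$ let $\cP^i\subset{}^{\mathfrak p}\cH^i(\cB)$ be the primitive part for $h$, and put $\cP=\bigoplus_i\cP^i[-i]$. By (H5) there is a canonical map $\cP\to\cB$, and the induced map
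\begin{equation}\label{lefschetz}
\bigoplus_{k=0}^{d} h^k\,\cP(-k)[-2k]\longrightarrow\cB
\end{equation}
is an isomorphism on perverse cohomology in degrees $\le d$. Its cone thus lies in perverse degrees $\ge d$, and $d$ tends to infinity with $r$. Since $\dim X$ is fixed, (\ref{lefschetz}) is an isomorphism on ordinary cohomology sheaves in low degrees. By (H3) it remains so after applying $\Gr^p$.

We first identify $\cP$. Apply $\cM^m_Z$ to (\ref{lefschetz}) and to (\ref{top}). In low degrees we obtain
$$\cM_Z^m(\cP)\cong\operatorname{coker}\big(h\colon\cM^{m-2}_Z(\cB)\to\cM_Z^m(\cB)\big)\cong\cM_Z^m(\cA_Y).$$
Each $\cP^i$ is a polarizable Hodge module. So $\cP$ is canonically a sum of terms $\IC_Z(\cL)[-m]$, where $\cL$ is a variation of Hodge structure. By Lemma \ref{mult}, the terms of low degree are exactly those with $Z=\bar S$, $m=2j$ and underlying local system $\cE_S^j$. By Proposition \ref{approx} these variations are of type $(j,j)$. Hence
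$$\cP=\bigoplus_{S,\,j}\IC_{\bar S}(\cE_S^j)(-j)[-2j]\ \oplus\ \cP',$$
where $j$ ranges up to a bound and $\cP'$ lies in perverse degrees above a bound, and both bounds tend to infinity with $r$.

Put $q_0=p+\dim X$. Applying $\Gr^p$ to the term indexed by $(S,j)$ gives $\IO^{p-j}_{\bar S}(\cE^j_S)[-j]$. This is zero for $j>p$, and otherwise it lies in degrees $\le q_0$. For large $r$ the complex $\Gr^p\cP'$ lies in degrees $>q_0$, by (H3). So $\tau_{\le q_0}\Gr^p\cP$ is the right hand side of the theorem.

For large $r$ we may also use (\ref{coh}) to form the composition
$$\tau_{\le q_0}\Gr^p\cP\longrightarrow\tau_{\le q_0}\Gr^p\cB\cong\bigoplus_{k=0}^ph^k\,\Omega^{p-k}_{[Y/G]}[-k]\longrightarrow\Omega^p_{[Y/G]},$$
where the last map is the projection on the term $k=0$. Let $q\le q_0$. By (\ref{lefschetz}), the first map identifies $\cH^q(\Gr^p\cP)$ with the cokernel of
$$h\colon\cH^{q-1}(\Gr^{p-1}\cB)\to\cH^q(\Gr^p\cB).$$
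By (\ref{coh}), the last map identifies this cokernel with $\cH^q(\Omega^p_{[Y/G]})$. So the composition is a quasi-isomorphism.
\end{proof}

\begin{rem}\label{natural}
Every step is canonical once $U$ has been chosen. The isomorphism therefore commutes with all the $G$-equivariant automorphisms of $Y$.
\end{rem}

Two vanishing theorems follow at once. The second extends the Kodaira--Akizuki--Nakano theorem to these stacks.

\begin{cor}
\begin{itemize}
\item[(i)] $\cH^q(\IO^p_X)=0$ for $q>p$.
\item[(ii)] Suppose that $X$ is projective, that $\cL$ is an ample line bundle on $X$, and that all the normal representations are orthogonal. Then
$$\rH^q(X,\Omega^p_{[Y/G]}\otimes\cL^{-1})=0\qquad\text{for }p+q<\dim Y-\dim G.$$
\end{itemize}
\end{cor}

\begin{proof}
On the open stratum $N=N^\nil$, so $\cE^0_S=\Q$. Hence $\IO^p_X$ is a summand of $\Omega^p_{[Y/G]}$, which lies in degrees $\le p$ because $\pi$ is affine. This is (i).

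For (ii), Saito's vanishing theorem (H3) kills the term $(S,j)$ when $p+q<\dim S+2j$. If $\cE^j_S\ne0$ then $2j\ge\dim N$ by Lemma \ref{pfaffian}. Finally $\dim S+\dim N=\dim Y-\dim G+\dim L$.
\end{proof}

\subsection{Compact groups}

Let $W$ be a real representation of a compact Lie group $H$. We regard the elements of the complex (\ref{koszul}) as equivariant polynomial maps $\xi\mapsto\omega(\xi)$ from $\fh$ to polynomial forms on $W$. Its homology is graded by the degree in $\xi$ and by the \emph{weight}, for which linear functions on $W$ and their differentials have weight one. The bigraded pieces are finite dimensional.

\begin{theorem}\label{linear}
There is an isomorphism (\ref{formula}) of $\C[W]^H$-modules that preserves the weight. It takes the part of degree $m$ in $\xi$ to the sum of the terms with $q+j=m$, where $j$ is the polynomial degree in $E_L$.
\end{theorem}

\begin{proof}
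Take $G=H_\C$ and $Y=W_\C$. Since $X$ is affine, the part of $\cK_k(H,W)$ of degree $m$ is $\rH^m(X,\Omega^{k+m}_{[Y/G]})$.

A real point $w$ has a closed $G$-orbit, and its stabilizer is $(H_w)_\C$. This gives a bijection between the isotropy classes $(L)$ of $W$ and the Luna strata $S_L$ \cite[\S5]{Sch}. The normal representation of $S_L$ is $N_L\otimes\C$. By Lemma \ref{pfaffian}, the complexified fiber of $\cE^j_{S_L}$ is the part $E_L^j$ of $E_L$ of degree $j$.

The map $\nu\colon X_L\to\bar S_L$ is finite \cite{Lu2}. Consider the open subset of $W^L_\C$ where the $G$-orbit is closed and the stabilizer is exactly $L_\C$. The group $(\Nor(L)/L)_\C$ acts freely on it, with quotient $S_L$. So over $S_L$ the map $\nu$ is a Galois covering with group $\Gamma=\pi_0(\Nor(L)/L)$. It trivializes $\cE^j_{S_L}$, and $\Gamma$ acts on the fiber by conjugation. Finite maps preserve intersection complexes, so
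$$\IO^p_{\bar S_L}(\cE^j_{S_L})\cong(\nu_*\IO^p_{X_L}\otimes E_L^j)^\Gamma .$$
Now apply Theorem \ref{main}. The weight is preserved by Remark \ref{natural}, applied to the dilations of $Y$.
\end{proof}

\begin{example}\label{klein}
Let $H=SU(2)$ act on $W=\mathbb H^2$. The isotropy groups are $1$ and $H$. The second contributes $E_H=c_2^2\,\C[c_2]$, where $c_2$ is the quadratic invariant of $\fh$. The variety $X_1$ is the cone over the Klein quadric $Z\subset\PP^5$.

Let $\tilde X$ be the blow-up of the vertex. By the decomposition theorem $\rH^q(X_1,\IO^p)$ and $\rH^q(\tilde X,\Omega^p)$ agree in positive weights. The part of weight $4$ of $\Omega^4_{\tilde X}$ is an extension of $\Omega^3_Z(2)=T_Z(-2)$ by the acyclic bundle $\cO_Z(-2)$. By the Euler sequence and the normal bundle sequence, the only cohomology of $T_Z(-2)$ is $\rH^1=\C$. So $\cK_3(H,W)$ contains a nonzero class of weight $4$ that is linear in $\xi$. As a check, the terms of $\Omega^4_{[Y/G]}$ in weight $4$ have dimensions $20,96,180,160,55$, with alternating sum $-1$.

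This class vanishes at $\xi=0$, and $W^\xi=0$ for $\xi\ne0$. It therefore restricts to zero on every fixed subspace. Thus forms on the inertia space do not see all of (\ref{formula}), and Theorem \ref{polar} needs a hypothesis.
\end{example}

\section{The inertia groupoid and Hochschild homology}

\subsection{Preliminaries}

Let $K$ be a compact Lie group acting on $M$. Functions are complex valued, with no condition on supports, and Hochschild homology is taken with completed tensor products. By \cite{Br,BG} (see also \cite{PPT}), $HH_*(C^\infty(K\ltimes M))$ is the homology of the complex $C^\infty(K\times M\times M^k)^K$, where $K$ acts on itself by conjugation and
\begin{multline*}
(bc)(g,y;x_1,\dots,x_{k-1})=c(g,y;y,x_1,\dots,x_{k-1})\\
+\sum_{i=1}^{k-1}(-1)^ic(g,y;\dots,x_i,x_i,\dots)+(-1)^kc(g,y;x_1,\dots,x_{k-1},gy).
\end{multline*}
The differential is linear over invariant functions of $(g,y)$. Hence $HH_k$ is the space of sections of a fine sheaf $\mathcal{HH}_k$ on $(K\times M)/K$. This sheaf vanishes outside $\Lambda/K$.

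Let $(s,x)\in\Lambda$, and use the exponential map to identify a neighborhood of $x$ with a ball in $T=T_xM$. Near $(s,x)$ put $F(g,y)=gy-y\in T$. The map
\begin{equation}\label{kappa}
\kappa(c)(g,y)=\int_{0\le t_1\le\dots\le t_k\le1}(d_{x_1}\cdots d_{x_k}c)(g,y;y+t_1F,\dots,y+t_kF)\,dt\ \in\wedge^kT^*_\C
\end{equation}
takes $b$ to the contraction $\iota_F$, up to sign. It is the usual comparison between the bar resolution and Connes' Koszul resolution \cite{Co}. In particular, for a small submanifold $\Sigma\subset K\times M$ through $(s,x)$, it is a quasi-isomorphism from $C^\infty(\Sigma\times M^\bullet)$ to $C^\infty(\Sigma)\otimes\wedge^\bullet T^*$.

\begin{definition}
A smooth equivariant family $g\mapsto\omega(g)\in\Omega^k(M)$ is \emph{horizontal} if, for every $g\in K$, the form $\omega(g)|_{M^g}$ is killed by contraction with the vector fields of $C(g)$. It is \emph{null} if all the forms $\omega(g)|_{M^g}$ are zero. The space $\Omega^k_{\rm bas}(\Lambda)$ of \emph{basic relative forms} is the quotient of the horizontal families by the null ones.
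\end{definition}

Thus a basic relative form is determined by its restrictions to the fixed manifolds. Brylinski's map is
$$\Phi(c)(g)=\tfrac1{k!}\,d_{x_1}\cdots d_{x_k}c\,\big|_{x_1=\dots=x_k=y}.$$
It agrees with $\kappa(c)$ at the points of $\Lambda$, so it takes boundaries to null families. It takes cycles to horizontal families, as one sees by differentiating $\iota_F\kappa(c)=0$ with respect to $g$ at a point of $\Lambda$.

We use the same words for equivariant families $\xi\mapsto\omega(\xi)\in\Omega^k(W)$ on a local model, with $W^\xi$ and the centralizer $\fh^\xi$ in place of $M^g$ and $C(g)$. The smooth families, with differential $\iota_{\xi w}$, form the \emph{smooth Koszul complex} of $(H,W)$. Its cycles are horizontal and its boundaries are null. So there is again a map $\Phi$ from its homology to $\Hor/\Null$.

\subsection{Local models}

\begin{lemma}\label{reduction}
Let $(s,x)\in\Lambda$ have local model $(H,W)$. The map $(\xi,w)\mapsto(se^\xi,w)$ identifies a neighborhood of the origin in $\{\xi w=0\}/H$ with a neighborhood of $(s,x)$ in $\Lambda/K$. Over it there are
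\begin{itemize}
\item an isomorphism from $\mathcal{HH}_k$ to the homology sheaf of the smooth Koszul complex, and
\item an injection from the sheaf of basic relative forms into $\Hor/\Null$.
\end{itemize}
They commute with $\Phi$ and with multiplication by smooth invariant functions.

The same holds for the smooth Koszul complex itself at a point $(\xi,w)$ with $\xi w=0$. The local model there is $H'=H_\xi\cap H_w$ acting on $W'=W^\xi\cap(\fh w)^\perp$.
\end{lemma}

\begin{proof}
The points $(se^\xi,w)$, with $(\xi,w)\in\fh\times W$ small, form an $H$-invariant submanifold $\Sigma_0$. Its tangent space at $(s,x)$ meets that of the $K$-orbit only in zero. So we can choose an $H$-invariant slice $\Sigma\supset\Sigma_0$ to this orbit in $K\times M$. Invariant chains over $K\Sigma$ are $H$-invariant chains over $\Sigma$. By (\ref{kappa}) their homology is that of $(C^\infty(\Sigma)\otimes\wedge^\bullet T^*)^H$.

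The differential of $F$ at $(s,x)$ has image $\fk x+(s-1)T=W^\perp$. The same is true on $\Sigma$, because $F$ vanishes on the orbit. Hence the component $F^\perp\colon\Sigma\to W^\perp$ is a submersion. It vanishes on $\Sigma_0$, whose codimension in $\Sigma$ is $\dim W^\perp$. After shrinking, $\Sigma_0$ is therefore the zero set of $F^\perp$. This proves the first assertion. It also shows that restriction to $C^\infty(\Sigma_0)\otimes\wedge^\bullet W^*$ is a quasi-isomorphism. On $\Sigma_0$ we have $F=A(\xi)\,\xi w$, where $A(\xi)=(e^\xi-1)/\xi$ is invertible, equivariant, and the identity on $W^\xi$. Applying $A(\xi)^*$ to $\wedge^\bullet W^*$ gives the smooth Koszul complex, and does not change the restrictions to $W^\xi$.

Basic relative forms are restricted in the same way. Let $g=se^\xi$ fix $w$, and let $\nu_x=(\fk x)^\perp$. Then $T_wM=\fk w+\nu_x$, and $\nu_x^g=W^\xi$ for small $\xi$. Taking $g$-invariants gives $T_wM^g=\fk^gw+W^\xi$. So a horizontal form that vanishes on $W^\xi$ vanishes on $T_wM^g$. This proves injectivity.

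The last statement is proved in the same way, with $F(\xi,w)=\xi w$ and $\Sigma_0$ open in $(\xi,w)+\fh'\times W'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hkr}]
Formula (\ref{formula}) is Theorem \ref{linear}. By Lemma \ref{reduction}, the stalk of $\mathcal{HH}_k$ is the homology of the germs at the origin of the smooth Koszul complex. We use the facts (A1) and (A2) of the Appendix.

Let $\cO=\C[\fh\times W]$, and let $\cO^\infty$ be the ring of all smooth germs. For a finitely generated $H$-equivariant $\cO$-module $V$, put $V^\infty=(V\otimes_{\cO}\cO^\infty)^H$. This functor is exact by (A1) and averaging. The natural map $V^H\otimes_\cR\cR^\infty\to V^\infty$ is onto by (A2), so $V^H=0$ implies $V^\infty=0$. The kernel and the cokernel of $V^H\otimes_\cR\cO\to V$ have no invariants. Therefore
$$V^\infty=(V^H\otimes_\cR\cO)^\infty=V^H\otimes_\cR\cR^\infty.$$
Taking for $V$ the homology of $\cO\otimes\wedge^\bullet W^*$ gives the description of the stalk.

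The differential is homogeneous, so Taylor expansion defines a map $\tau$ from the stalk to the product of the graded pieces of $\cK_k(H,W)$. By Borel's construction with invariant cut-off functions, a formal sum of homogeneous cycles is the Taylor series of a smooth cycle. So $\tau$ is onto, and it remains onto on global sections because the sheaf is fine.

Let $\fm$ be the maximal ideal of $\cR^\infty$. We claim that
$$\ker\tau=\bigcap_a\fm^a\,\mathcal{HH}_{k,(s,x)}.$$
The inclusion $\supset$ is clear. Conversely, by Borel's theorem a class in $\ker\tau$ is represented by a cycle that is flat at the origin. Its quotient by any power of $|\xi|^2+|w|^2$ is again a smooth cycle, and the claim follows. In particular $\ker\tau$ does not depend on any choice.

Suppose now that all the Taylor expansions of a class vanish. Represent it near $(s,x)$ by a cycle $z$ of the smooth Koszul complex. By the claim, at each nearby point with $\xi w=0$ the cycle $z$ agrees with a boundary to arbitrarily high order. At the other points the complex is exact. By Krull's theorem the Taylor series of $z$ is everywhere a formal boundary. By (A1) and averaging, $z$ is a boundary. So the class is zero.
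\end{proof}

\begin{rem}
By \cite{PPT}, the Hochschild homology of a proper Lie groupoid is the space of sections of a sheaf on its orbit space. The stalk at an orbit is the stalk at the origin for the action of the isotropy group on the normal space. Theorem \ref{hkr} applies to all these linear actions.
\end{rem}

\section{Polar actions}

\subsection{Representations}

An orthogonal representation $W$ of $H$ is \emph{polar} if some linear subspace $\fa$, called a section, meets all the orbits and is orthogonal to them. We use two standard facts \cite{DK,PT}. First, for $w\in\fa$ the representation of $H_w$ on $\nu_w=(\fh w)^\perp$ is polar, with section $\fa$. Second, restriction identifies $\C[W]^H$ with the invariants of a finite group acting on $\fa$.

\begin{lemma}\label{fixed}
Let $W$ be polar and let $A\subset H$ be a closed subgroup. For $w$ in a dense subset of $W^A$ we have $W^A=\fh^Aw\oplus\nu_w^{H_w}$. Moreover, the representation of the centralizer $C(A)$ on $W^A$ is polar.
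\end{lemma}

\begin{proof}
In any open subset of $W^A$ choose $w$ with $H_w$ minimal. For small $v\in\nu_w^A$ we have $H_{w+v}\subset H_w$, so these groups are equal. Hence $\nu_w^A=\nu_w^{H_w}$. Taking $A$-invariants in $W=\fh w\oplus\nu_w$ gives the first claim.

Thus $\nu_w^{H_w}$ is the normal space at $w$ to a $C(A)$-orbit in $W^A$. It meets every orbit, for instance at a maximum of $\langle\,\cdot\,,w\rangle$. A section $\fa$ through $w$ meets all the $H_w$-orbits in $\nu_w$, so it contains $\nu_w^{H_w}$. Therefore $\nu_w^{H_w}$ is orthogonal to the orbits it meets.
\end{proof}

The groups $\Nor(L)^0$ and $C(L)^0$ have the same orbits in $W^L$. So for polar $W$ each $X_L$ is the quotient of a vector space by a finite group. Its complex $\IO^k$ is then the torsion-free sheaf of invariant $k$-forms. We write $\Omega^k(X_L)$ for its sections. Formula (\ref{formula}) becomes
\begin{equation}\label{polarformula}
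\cK_k(H,W)\cong\bigoplus_{(L)}\big(\Omega^k(X_L)\otimes E_L\big)^{\Nor(L)} .
\end{equation}

\begin{proposition}\label{polynomial}
If $W$ is polar, then $\Phi$ is an isomorphism from $\cK_k(H,W)$ to the space of horizontal polynomial families modulo null ones.
\end{proposition}

\begin{proof}
\emph{Injectivity.} We use induction over the closed subgroups of $H$. Splitting off $W^H$ tensors both sides with the polynomial forms on $W^H$, so we may assume $W^H=0$. We claim:
\begin{itemize}
\item[$(*)$] if $z$ is a cycle and all the forms $z(\xi)|_{W^\xi}$ vanish away from $w=0$, then $[z]$ lies in the summand $L=H$ of (\ref{polarformula}).
\end{itemize}
Suppose that $[z]$ has a nonzero component for some $L\ne H$. That summand is torsion-free on $\bar S_L$. So the support of $[z]$ in $X$ contains $\pi(w)$ for a real point $w\neq0$ with $H_w=L$. By the slice theorem and \S\ref{forms}(a), the restriction of $z$ to $\fl\times(w+\nu_w)$ is then nonzero in $\cK_k(L,\nu_w)$. But this restriction is null, which contradicts the induction hypothesis. This proves $(*)$.

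The summand $L=H$ has weight zero. The part of weight zero of the Koszul complex is $\C[\fh]^H$, and $\Phi$ is injective on it. So $\Phi$ is injective.

\emph{The ideals $E_L$.} Let $E_L'\supset E_L$ be the ideal of invariant polynomials that vanish at all $\xi\in\fl$ with $N_L^\xi\ne0$. Apply $(*)$ to the polar representation $(L,N_L)$ and to the elements of $E'_L$. It shows that $E_L'$ embeds, degree by degree, in a summand isomorphic to $E_L$. Hence $E'_L=E_L$.

\emph{Surjectivity.} For a horizontal $\omega$, let $\omega_L$ be its restriction to $\fl\times W^L$. It is $\Nor(L)$-invariant, and its values are basic forms for $C(L)^0$. Such a form defines a rational form on $X_L$ that is regular on a section, and so an element of $\Omega^k(X_L)$. Thus
$$\omega_L\in\big(\Omega^k(X_L)\otimes\C[\fl]^L\big)^{\Nor(L)}.$$
If $\omega$ is null, then all the $\omega_L$ vanish. The converse follows from Lemma \ref{fixed}, with $A$ the closure of $\exp(\R\xi)$.

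Suppose that $\omega_{L'}=0$ for all the isotropy groups $L'\subsetneq L$. Let $L=H_w$, and let $\xi\in\fl$ kill a small nonzero $v\in N_L$. Then $L'=H_{w+v}$ is a proper subgroup of $L$, with $\xi\in\fl'$ and $W^L\subset W^{L'}$. So $\omega_L(\xi)=0$. This shows that $\omega_L$ has coefficients in $E'_L=E_L$.

Order the isotropy classes so that smaller groups come first, and filter $\Hor/\Null$ by the vanishing of the successive $\omega_L$. We have shown that the graded pieces embed in the terms of (\ref{polarformula}). So in each bidegree the dimension of $\Hor/\Null$ is at most that of $\cK_k(H,W)$. Since $\Phi$ is injective, it is bijective.
\end{proof}

\begin{cor}\label{chevalley}
Let $G$ be a connected complex reductive group, with Cartan subalgebra $\ft$ and Weyl group $\mathcal W$. Then restriction is an isomorphism
$$\rH_k\big(\C[\fg\times\fg]\otimes\wedge^\bullet\fg^*,\ \iota_{[\xi,w]}\big)^G\ \cong\ \big(\C[\ft\times\ft]\otimes\wedge^k\ft^*\big)^{\mathcal W}.$$
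\end{cor}

\begin{proof}
Let $H$ be a compact form of $G$ and take $W=\fh$, which is polar. The isotropy groups $L$ are connected of maximal rank, and $N_L=[\fl,\fl]$. The Pfaffian is zero unless $L$ is a maximal torus. So the filtration in the last proof has a single nonzero step, given by restriction to $\ft\times\ft$.
\end{proof}

This statement was conjectured in \cite{BFPRW}. Its analogue for groups, and the case $k=0$, are obtained in \cite{LNY} from a spectral description of the affine Hecke category.

\subsection{Manifolds}

It remains to pass from polynomial forms to smooth forms.

\begin{lemma}\label{smooth}
If $W$ is polar, every smooth horizontal family on $\fh\times W$ is the sum of a cycle and a null family.
\end{lemma}

\begin{proof}
Let $\fh_0=\{\xi\in\fh^H\mid\xi W=0\}$, and let $R$ be the orthogonal complement of $\fh_0\times W^H$ in $\fh\times W$. We use induction on $\dim R$. If $R=0$, every family is a cycle.

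The three conditions involve only the variables of $R$, and the other variables are parameters. Let $\Cyc$, $\Null$ and $\Hor$ be the corresponding Fr\'echet spaces of vector valued functions on $R$. They are modules over the invariant functions, and they are stable under dilations of $R$. By (A3) it suffices to prove that $\Cyc\oplus\Null\to\Hor$ is onto.

This holds near the orbit of each point $(\xi,w)\ne0$ of $R$. If $\xi w\ne0$, every family is null there. If $\xi w=0$, let $(H',W')$ be the local model of Lemma \ref{reduction}. It is polar by Lemma \ref{fixed}. We have $\fh_0'\supset\fh_0+\R\xi$ and $(W')^{H'}\supset W^H+\R w$, so $\dim R'<\dim R$. By induction $\Phi$ is onto for $(H',W')$. By Lemma \ref{reduction} it is then onto on germs at $(\xi,w)$.

By a partition of unity, the lemma therefore holds for families that vanish near $0\in R$. Moreover, a horizontal family supported in $\{\frac12\le|\rho|\le2\}$ is the sum of a cycle and a null family supported in $\{\frac14\le|\rho|\le4\}$.

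Now let $\omega\in\Hor$. The homogeneous terms of its Taylor series at $0$ are horizontal. By Proposition \ref{polynomial} each is the sum of a cycle and a null family. Using Borel's construction we may thus assume that $\omega$ is flat at $0$. We may also assume that it is supported in the unit ball.

Choose an invariant $\psi$, supported in $\{\frac12\le|\rho|\le2\}$, with $\sum_{i\ge0}\psi(2^i\rho)=1$ for $0<|\rho|\le1$. Put $\omega_i(\rho)=\psi(\rho)\,\omega(2^{-i}\rho)$. By flatness, every seminorm of $\omega_i$ is $O(2^{-ai})$ for all $a$. By (A3) we can write $\omega_i=z_i+n_i$, where the cycles $z_i$ and the null families $n_i$ are supported in the larger annulus and satisfy the same estimates. Then $\sum z_i(2^i\rho)$ and $\sum n_i(2^i\rho)$ converge in $C^\infty$, to a cycle and to a null family. Their sum is $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polar}]
All the local models are polar, by Lemma \ref{fixed}. So $\Phi$ is onto on stalks by Lemmas \ref{reduction} and \ref{smooth}. It is onto on sections by a partition of unity.

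Suppose that $\Phi(c)=0$. In each local model $c$ is represented by a null cycle. The homogeneous terms of its Taylor series are null, so they are boundaries by Proposition \ref{polynomial}. All the Taylor expansions of $c$ therefore vanish, and $c=0$ by Theorem \ref{hkr}.
\end{proof}

\begin{rem}
The decomposition (\ref{formula}) is linear over $\C[W]^H$, but in general not over $\C[\fh]^H$. For actions that are not polar we do not claim that these local decompositions glue to a decomposition of the sheaf $\mathcal{HH}_k$.
\end{rem}

\section{Appendix}

We collect here the results on Hodge modules and on smooth functions that were used above.

\subsection{Hodge modules}

Our references are \cite{Sa1,Sa2}; a convenient summary is in \cite{KS}. For a quasi-projective variety $X$, the graded pieces of the de Rham complex define triangulated functors
$$\Gr^p:=\operatorname{gr}^F_{-p}\operatorname{DR}(\,\cdot\,)[p]\colon D^b\mathrm{MHM}(X)\longrightarrow D^b_{\rm coh}(X).$$
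If $X$ is smooth then $\Gr^p\Q_X=\Omega^p_X$. In general $\Gr^p(\cC(-j)[-2j])=(\Gr^{p-j}\cC)[-j]$.

Let $Z$ be an irreducible variety of dimension $d$, and let $\cE$ be a polarizable variation of Hodge structure on a smooth dense open subset. We normalize the intersection complex $\IC_Z(\cE)$ so that it restricts to $\cE$ in degree zero. Thus $\IC_Z(\cE)[d]$ is a Hodge module. Every polarizable Hodge module is canonically a sum of such modules, one for each support. A rational local system with finite monodromy is regarded as a variation of type $(0,0)$.

\begin{definition}
For $\cE$ with finite monodromy, $\IO^p_Z(\cE):=\Gr^p\,\IC_Z(\cE)$. We omit $\cE$ when it is $\Q$.
\end{definition}

These complexes vanish unless $0\le p\le d$. If $Z$ is the quotient of a smooth variety by a finite group, then $\IO^p_Z$ is the sheaf of invariant $p$-forms. We use the following facts.

\begin{itemize}
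\item[(H1)] $\Gr^p$ commutes with projective direct images and with restriction to open subsets.
\item[(H2)] $R\mathcal{H}om(\IO^{d-p}_Z,\omega^\bullet_Z)\cong\IO_Z^p[d]$, where $\omega_Z^\bullet$ is the dualizing complex.
\item[(H3)] If a Hodge module $\cC$ has support of dimension $a$, then $\operatorname{gr}^F_{-p}\operatorname{DR}(\cC)$ lies in degrees $[-a,0]$. (The upper bound holds by definition, and the lower one follows by duality.) If $X$ is projective and $\cL$ is ample, then $\operatorname{gr}^F_{-p}\operatorname{DR}(\cC)\otimes\cL^{-1}$ has no hypercohomology in negative degrees.
\item[(H4)] The first Chern class of a line bundle gives maps $\cC(-1)[-2]\to\cC$. For the constant sheaf on a smooth variety, the induced map $\Omega^{p-1}[-1]\to\Omega^p$ is the product with the Chern class in $\rH^1(\Omega^1)$, up to a normalizing constant.
\item[(H5)] Let $f\colon Z\to X$ be projective, let $h$ be $f$-ample, and put $\cB=f_*\IC_Z$. The perverse cohomology objects ${}^{\mathfrak p}\cH^i(\cB)$ are polarizable Hodge modules, and $h^a\colon{}^{\mathfrak p}\cH^{d-a}(\cB)\to{}^{\mathfrak p}\cH^{d+a}(\cB)(a)$ is an isomorphism for $a\geq0$. For $i\le d$ let $\cP^i$ be the kernel of $h^{d-i+1}$ on ${}^{\mathfrak p}\cH^i(\cB)$. By \cite{De} its inclusion lifts to a map $\cP^i[-i]\to\cB$ that depends only on $h$.
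\end{itemize}

\subsection{Smooth functions}

\begin{itemize}
\item[(A1)] Smooth germs on $\R^n$ are flat over polynomials. A smooth vector valued function on an open set lies in the image of a polynomial matrix if its Taylor series at every point lies in the formal image \cite[Ch.~VI]{Ma}.
\item[(A2)] For a compact group, the smooth equivariant germs between two representations are generated, over the smooth invariant germs, by the polynomial ones \cite{Po}.
\item[(A3)] A surjection of Fr\'echet spaces remains onto after completed tensor product with a nuclear Fr\'echet space \cite{Tr}. So smooth families can be lifted along it, and so can sequences whose seminorms are $O(2^{-ai})$ for all $a$.
\end{itemize}

\end{document}
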